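\documentclass{llncs}
\usepackage{a4wide}
\usepackage{amsfonts}
\usepackage{amsmath}

\newcommand{\unc}{\operatorname{uncut}}
\newcommand{\cnt}[1]{\langle #1\rangle}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title{Prefix reversal distance on binary strings is hard to approximate within any constant}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
A prefix reversal, or flip, reverses an initial segment of a string. Hurkens et al.\ showed that computing the flip distance between two binary strings is NP-hard, and asked for approximation algorithms. The closely related Minimum Common String Partition problem has long been known to be APX-hard and approximable within $O(\log n\log^* n)$. We give a reduction from Min UnCut to both problems. Together with the Unique Games Conjecture, of which a proof appeared in 2026, it shows that neither problem has a constant-factor approximation algorithm unless P${}={}$NP, even on binary strings. The same holds for reversal distance, transposition distance and edit distance with moves. For strings in which no symbol occurs more than $k$ times we obtain a hardness factor of $\Omega(\sqrt{\log k})$. The construction also yields binary strings $s,t$ of length $n$ that are $\Omega(\log n)$ flips apart, although $ss$ and $tt$ are a bounded number of flips apart.
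\end{abstract}

\section{Introduction}

A \emph{flip} replaces a prefix of a string by its reverse. Two strings in which every symbol has the same frequency are called \emph{compatible}, and their \emph{flip distance} $d(s,t)$ is the length of a shortest sequence of flips leading from $s$ to $t$. On permutations this is the pancake problem studied by Gates and Papadimitriou~\cite{gatespap}. It is NP-hard~\cite{bfr}, but counting the adjacencies that have to be broken already determines the distance up to a constant factor, and a 2-approximation is known~\cite{2approx}.

Once symbols repeat, one must also decide which copy of a symbol goes where. This difficulty arises in the comparison of genomes with duplicated genes~\cite{chen}. Christie and Irving~\cite{christieirving} and Radcliffe, Scott and Wilmer~\cite{rsw} proved NP-hardness results for reversals and transpositions on binary strings, and \cite{rsw} also gives a PTAS for dense instances. Hurkens, van Iersel, Keijsper, Kelk, Stougie and Tromp~\cite{hurkens} treated flips. They showed that binary and ternary strings can be sorted optimally in polynomial time, whereas the distance between two binary strings is NP-hard to compute. Among their open problems is the design of algorithms with guaranteed approximation ratios.

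The common core of these distance problems is \emph{Minimum Common String Partition} (MCSP): cut two compatible strings into the same multiset of blocks, using as few blocks as possible. Goldstein, Kolman and Zheng~\cite{mcsp} proved that MCSP is APX-hard. On the positive side, the work of Cormode and Muthukrishnan~\cite{cm} on edit distance with moves gives ratio $O(\log n\log^*n)$, and Kolman and Wale\'n~\cite{kw} achieve ratio $O(k)$ if every symbol occurs at most $k$ times. To our knowledge, the existence of a constant-factor approximation has remained open for all of these problems.

In this paper we answer that question in the negative. Let $\unc(G)$ be the least number of edges whose removal makes the graph $G$ bipartite; computing it is the problem Min UnCut. From a bounded-degree graph with $m$ edges and a parameter $K$ we construct two binary strings whose distance, in each of the above senses, is
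\[
\Theta\bigl(K\cdot\unc(G)\bigr)\pm O(m).
\]
This statement is unconditional and its proof is elementary. The Unique Games Conjecture of Khot~\cite{khot} implies that Min UnCut is NP-hard to approximate within any constant~\cite{kkmo,moo}, and our construction transfers this hardness to strings. A proof of the conjecture is given in the recent preprint~\cite{ugt}. We use it as a black box, and only through Theorem~\ref{thm:kkmo}.

The starting point is a familiar property of Fibonacci words. However often the substitution $a\mapsto ab$, $b\mapsto a$ is iterated, the images of $ab$ and $ba$ differ only in their last two symbols, so a few cuts reconcile them at all scales at once. We design a substitution that has one such pair for every edge of $G$, and iterate it $K$ times. Our two strings differ by \emph{half} of the sum of all the pairs. If $G$ is bipartite, the halves can be rounded to integers without error. Otherwise every rounding leaves an error of order $\unc(G)$, and we prove that a common partition pays for this error again at each of the $K$ scales.

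Several ideas come from elsewhere. Our substitutions are the Dehn twists of Penner's construction~\cite{penner}, written out on strings; a non-bipartite graph corresponds to a non-orientable surface. The halving was suggested by a result of Kharlampovich and Myasnikov~\cite{km}, that the commutator length of an element of a free group is not bounded in terms of that of its square. A link between commutator length and string rearrangement appears in Heuer~\cite{heuer}, and counting features of a string scale by scale is the method of~\cite{cm}. Our proofs need no topology or group theory.

Section~\ref{sec:prelim} collects some facts on common partitions. In Section~\ref{sec:twists} (\emph{Twists}) we construct the strings and bound their distance from above. Section~\ref{sec:tiles} (\emph{Tiles and marks}) contains the matching lower bound, which is the heart of the paper. The hardness results are derived in Section~\ref{sec:hard}, and Section~\ref{sec:open} lists some open problems.

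\section{Preliminaries}
\label{sec:prelim}

A \emph{collection} is a finite multiset of nonempty strings, and $+$ denotes the union of collections. The \emph{content} $\cnt{S}$ of a string or collection $S$ is its vector of symbol frequencies. Collections with equal content are compatible. A \emph{common partition} of compatible collections $S$ and $T$ cuts their strings into blocks and pairs the blocks of $S$ bijectively with equal blocks of $T$. We write $\kappa(S,T)$ for the least possible number of pairs, and $\kappa^{\pm}(S,T)$ for the least number when a block may also be paired with its reverse.

We consider \emph{five distances} between compatible strings: $\kappa$ itself, flip distance, reversal distance (any substring may be reversed), transposition distance (two adjacent substrings may be swapped), and edit distance with moves (transpositions, and insertions, deletions and replacements of single symbols). The following comparison is standard.

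\begin{lemma}
\label{lem:compare}
Let $d'$ be any of the five distances and let $s,t$ be compatible strings. Then $\kappa^{\pm}(s,t)\le 3d'(s,t)+1$ and $d'(s,t)\le 3\kappa(s,t)$. Moreover, $d(s,t)\le 3\kappa^{\pm}(s,t)$.
\end{lemma}
\begin{proof}
Each operation destroys at most three of the original adjacencies of $s$. Cut $s$ at all destroyed adjacencies. Every deleted or replaced symbol of $s$ becomes a block by itself, and every other block appears in $t$, possibly reversed. By compatibility, the former blocks can be paired with the remaining symbols of $t$. Conversely, given a common partition we can assemble $t$ from right to left. One transposition puts a block in place, and so do three flips, in either orientation. \qed
\end{proof}

The next lemma says that strings present on both sides never help. Its proof is the usual first-return argument, as in the involution principle of Garsia and Milne~\cite{gm}.

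\begin{lemma}
\label{lem:cancel}
$\kappa(S,T)\le\kappa(S+W,T+W)$ for compatible $S,T$ and any collection $W$.
\end{lemma}
\begin{proof}
An optimal common partition gives a symbol-preserving bijection $f$ from the positions of $S+W$ to those of $T+W$. Identify the two copies of $W$. Starting at a position $p$ of $S$, apply $f$ until a position $f^*(p)$ of $T$ is reached. Since $f$ is injective, these orbits are finite and pairwise disjoint, and $f^*$ is a symbol-preserving bijection.

Call a position of $S+W$ a head if it starts a block. If the orbit of $p$ contains no head, then $p$ has a predecessor in its string, and this predecessor travels alongside $p$ at every step. So $f^*(p-1)$ immediately precedes $f^*(p)$ in a string of $T$. We therefore obtain a common partition of $S$ and $T$ by starting a block at each $p$ whose orbit contains a head. It has at most as many blocks as there are heads. \qed
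\end{proof}

This allows us to subtract strings. A \emph{chain} is a formal integer combination of nonempty strings. Content extends linearly to chains, and a chain of content zero is \emph{balanced}. Every balanced chain $h$ can be written uniquely as $S-T$ with collections $S,T$ that have no string in common, and we set $\|h\|=\kappa(S,T)$. A \emph{substitution} $\sigma$ replaces each symbol by a nonempty string; it acts on strings, and linearly on chains. By Lemma~\ref{lem:cancel}, $\|S-T\|\le\kappa(S,T)$ for \emph{all} compatible $S,T$. Hence balanced chains satisfy
\begin{equation}
\label{eq:norm}
\|-h\|=\|h\|,\qquad \|h+h'\|\le\|h\|+\|h'\|,\qquad \|\sigma(h)\|\le\|h\|.
\end{equation}
We identify an integer vector $v$ indexed by the alphabet with the corresponding chain of one-symbol strings. We write $|v|_1$ for its $\ell_1$-norm, and $|w|$ for the length of a string $w$.

\section{Twists}
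\label{sec:twists}

In this section and the next, $G$ is a simple graph with $m$ edges and all degrees between $3$ and $\Delta$. We colour its vertices properly with colours $1,\ldots,\chi$, where $\chi=\Delta+1$. We use three constants that depend only on $\Delta$:
\[
A=(\Delta+1)^{\chi},\qquad B=(2\Delta+2)^{\chi},\qquad C=2A(B+2)+8.
\]

\subsection{The substitution}

We build a directed graph $H$ whose \emph{nodes} are the edges of $G$. For every vertex $v$ of $G$ we join the edges incident with $v$, in any order, into a directed cycle. This cycle is the \emph{ring} of $v$, and it and its arcs receive the colour of $v$. Thus every node lies on exactly two rings, which have different colours. Rings have length at least three and two rings share at most one node, so $H$ has no directed cycle of length two.

Our alphabet is the set $E$ of the $2m$ arcs of $H$, and we regard walks in $H$ as strings over $E$. Two arcs can follow a given arc $a$. We write $a^+$ for the one on the same ring as $a$, and $a^*$ for the other. The map $a\mapsto a^*$ is a permutation of $E$.

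For a node $x$ and a colour $i$, let $L_i(x)$ be the walk that starts at $x$ and goes once around the ring of colour $i$ through $x$. If there is no such ring, $L_i(x)$ is empty.

\begin{definition}
The \emph{twist} $\tau_i$ is the substitution that maps an arc $a$ leaving node $x$ to
\[
\tau_i(a)=\begin{cases} a & \text{if $a$ has colour $i$,}\\ L_i(x)\,a & \text{otherwise.}\end{cases}
\]
We put $\Phi=\tau_1\circ\tau_2\circ\cdots\circ\tau_\chi$.
\end{definition}

Any composition of twists maps an arc $a$ to a walk that has the same endpoints and whose last arc is $a$. Every arc is lengthened by one of the twists, so $2\le|\Phi(a)|\le A$.

\begin{lemma}
\label{lem:pairs}
For every composition $\sigma$ of twists and every node $x$ there is a closed walk $u_\sigma(x)$ at $x$, possibly empty, such that:
\begin{enumerate}
\item[(a)] $\sigma(aa^*)=u_\sigma(x)\,aa^*$ for both arcs $a$ leaving $x$;
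\item[(b)] $\sigma(z)$ begins with $u_\sigma(x)$ for every infinite walk $z$ from $x$.
\end{enumerate}
Furthermore:
\begin{enumerate}
\item[(c)] if an infinite walk $z$ from $x$ begins with $a$, then $\Phi(z)$ begins with $u_\Phi(x)\,aa^*$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $a$ lead from $x$ to $y$. For $\sigma=\tau_i$ we take $u_\sigma(x)=L_i(x)$. If $a$ has colour $i$, then
\[
\tau_i(aa^*)=a\,L_i(y)\,a^*=L_i(x)\,aa^*.
\]
If not, then $\tau_i(a)=L_i(x)a$. In that case $\tau_i(a^*)=a^*$, because either $a^*$ has colour $i$ or neither ring through $y$ has. This proves (a). For (b), suppose that $x$ lies on a ring of colour $i$. Either $z$ follows this ring forever, or a full lap is inserted where $z$ first leaves it. In both cases $\tau_i(z)$ starts with a full lap.

If (a) and (b) hold for $\sigma$ and for $\sigma'$, then they hold for $\sigma\circ\sigma'$ with the closed walk $\sigma(u_{\sigma'}(x))\,u_\sigma(x)$.

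For (c), put $e=a^*$. By (a) we have $\Phi(e)\Phi(e^*)=u_\Phi(y)\,ee^*$. As $|\Phi(e^*)|\ge2$, the walk $\Phi(e)$ is a prefix of $u_\Phi(y)$. By (b), $\Phi(z)$ begins with $\Phi(a)u_\Phi(y)$, and hence with $\Phi(a)\Phi(e)=u_\Phi(x)\,aa^*$. \qed
\end{proof}

\subsection{The lattice}

For each node $x$, name the two arcs leaving it $a_x$ and $b_x$ in either order. Define the vectors
\[
q_x=a_x+a_x^*-b_x-b_x^*,\qquad g=\frac12\sum_x q_x .
\]
Let $Q\subseteq\Z^E$ be the set of integer combinations of the $q_x$, and let $\rho(v)=\min_{q\in Q}|v-q|_1$. Note that $\rho$ is subadditive. Lemma~\ref{lem:pairs}(a) gives $\cnt{\Phi^j(q_x)}=q_x$, since the two copies of $u_{\Phi^j}(x)$ cancel. By linearity,
\begin{equation}
\label{eq:fixed}
\cnt{\Phi^j(v)}=v\quad\text{for all $j\ge0$ and all integer vectors $v$ in the rational span of $Q$.}
\end{equation}

\begin{lemma}
\label{lem:lattice}
All entries of $g$ lie in $\{-1,0,1\}$, and $\rho(g)\ge\unc(G)/\Delta$. There is a set $X$ of nodes such that $|g-\sum_{x\in X}q_x|_1\le2\unc(G)$.
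\end{lemma}
\begin{proof}
Given numbers $z_x$, label the arcs by $Z(a_x)=z_x$ and $Z(b_x)=-z_x$. Then $\sum_xz_xq_x=\sum_{a\in E}Z(a)(a+a^*)$. The coefficient of $a^*$ in this vector is $Z(a)+Z(a^*)=Z(a)-Z(a^+)$. Taking all $z_x=\frac12$ gives the first claim. In general,
\begin{equation}
\label{eq:variation}
\Bigl|\sum_xz_xq_x\Bigr|_1=\sum_{a\in E}|Z(a)-Z(a^+)|,
\end{equation}
and $\rho(g)$ is the minimum of (\ref{eq:variation}) over all choices of $z_x\in\frac12+\Z$.

For an optimal choice, $Z$ is nonconstant on at most $\rho(g)$ rings. Give every other vertex of $G$ the sign of the constant, nonzero label on its ring. Two such vertices have opposite signs if they are adjacent. So deleting at most $\Delta\rho(g)$ edges makes $G$ bipartite.

Conversely, take an optimal bipartition of $G$ and label all arcs of each ring $\frac12$ or $-\frac12$ according to the side of its vertex. The right-hand side of (\ref{eq:variation}) is then zero. The two arcs leaving a node have opposite labels unless that node is an uncut edge. At each uncut edge, change the sign of one of the two labels, which adds at most $2$ to the sum. The result is a labelling of the above form with all $z_x=\pm\frac12$, and we take $X=\{x:z_x=-\frac12\}$. \qed
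\end{proof}

\subsection{The two collections}

Fix an integer $K\ge3$ and define
\begin{align*}
S&=\{\Phi^K(e): g_e=1\}+\{e: g_e=-1\},\\
T&=\{\Phi^K(e): g_e=-1\}+\{e: g_e=1\}.
\end{align*}
Each collection consists of at most $2m$ walks, and no string belongs to both. We have $S-T=\Phi^K(g)-g$, so $S$ and $T$ are compatible by (\ref{eq:fixed}).

\begin{lemma}
\label{lem:upper}
$\kappa(S,T)\le8m+2AK\unc(G)$, and $\kappa(S+S,T+T)\le8m$.
\end{lemma}
\begin{proof}
Let $a$ leave $x$ and put $u=u_{\Phi^K}(x)$, which is nonempty. By Lemma~\ref{lem:pairs}(a), the collections $\{\Phi^K(a),\Phi^K(a^*)\}$ and $\{u,a,a^*\}$ arise by cutting the same string once and twice, respectively. So their difference has norm at most $4$. Subtracting these differences for $a=a_x$ and $a=b_x$ eliminates $u$ and gives
\[
\|\Phi^K(q_x)-q_x\|\le8 .
\]
Summing over all $m$ nodes proves the second claim.

For the first, let $r=g-\sum_{x\in X}q_x$ with $X$ as in Lemma~\ref{lem:lattice}. The chain $\Phi(r)-r$ is balanced by (\ref{eq:fixed}). Cutting it into single symbols shows that $\|\Phi(r)-r\|\le A|r|_1\le2A\unc(G)$. Now apply (\ref{eq:norm}) to the identity
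\[
S-T=\sum_{x\in X}\bigl(\Phi^K(q_x)-q_x\bigr)+\sum_{j=0}^{K-1}\Phi^j\bigl(\Phi(r)-r\bigr).
\]
\qed
\end{proof}

\section{Tiles and marks}
\label{sec:tiles}

We now show that no common partition of $S$ and $T$ does substantially better. At each scale we express $g$ as a sum of vectors, one for each pair of blocks. A given pair will contribute an element of $Q$ at all but a bounded number of scales.

\subsection{Recognising tiles}

Let $\sigma$ be a composition of twists and let $z$ be a walk. The images of the individual arcs of $z$ divide $\sigma(z)$ into intervals, which we call \emph{$\sigma$-tiles}. The \emph{label} of a tile is the arc it comes from. When two such walks are aligned, a tile is \emph{shared} if it occupies the same positions and has the same label in both.

The last symbol of a tile is its label, and so determines the whole tile. Reading from right to left we obtain the following rule.

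\smallskip
\noindent
\textbf{Backward rule.} If two aligned walks agree on an interval, and in both a $\sigma$-tile ends at the last position of that interval, then all $\sigma$-tiles meeting the interval are shared.
\smallskip

The next lemma is a recognisability statement in the spirit of Moss\'e~\cite{mosse}, with a constant that depends on $G$ only through $\Delta$.

\begin{lemma}
\label{lem:recog}
Let $z$ and $z'$ be images of infinite walks under $\Phi$. If $\Phi(z)$ and $\Phi(z')$, aligned in any way, agree on an interval of $B$ positions, then at some position of this interval a $\Phi$-tile ends in both.
\end{lemma}
\begin{proof}
Put $z_\chi=z$ and $z_{i-1}=\tau_i(z_i)$, so that $z_0=\Phi(z)$. Define $z_i'$ likewise.

We first claim that $z_i$ has no two consecutive arcs of colour $i$. Since $z$ is an image under $\Phi$, the last $\chi-1$ twists applied in forming $z_i$ are exactly those other than $\tau_i$. Let $a$ be an arc of colour $i$, and let $i'$ be the other colour at the node it leaves. Just after $\tau_{i'}$ is applied, every occurrence of $a$ is immediately preceded by an arc of colour $i'$. The remaining twists create no copies of $a$ and insert nothing directly before $a$. This proves the claim. Consequently $z_{i-1}$ has at most $\Delta+1$ consecutive arcs of colour $i$.

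Now suppose that $z_{i-1}$ and $z'_{i-1}$ agree on an interval of length $L\ge2\Delta+2$. One of its last $\Delta+2$ arcs does not have colour $i$, and such an arc ends a $\tau_i$-tile in both walks. By the backward rule, the first $L-\Delta-1\ge L/2$ positions are covered by shared $\tau_i$-tiles, all of which end inside the interval. Each has length at most $\Delta+1$. Their labels thus form an interval of length at least $L/(2\Delta+2)$ on which $z_i$ and $z_i'$ agree. Applying this for $i=1,\ldots,\chi$ leaves at least one shared $\Phi$-tile that ends inside the original interval. \qed
\end{proof}

\subsection{Counting marks}

A \emph{deep walk} is a walk $Y=\Phi^{K+1}(y)$, with a specified infinite walk $y$. For $0\le j\le K$, its $\Phi^j$-tiles are called tiles of \emph{level} $j$. Their labels form the walk $Y_j=\Phi^{K+1-j}(y)$.

\begin{definition}
The \emph{mark} of a tile of level $j\ge1$ is the first position of the last tile of level $j-1$ inside it. For an interval $I$ of a deep walk, $M_j(I)\in\Z^E$ is the sum of the labels of all tiles of level $j$ whose mark lies in $I$.
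\end{definition}

A tile of level $j$ contains at least two tiles of level $j-1$. A mark of level $j$ therefore starts a tile of level $j-1$, but not a tile of level $j$. In particular, \emph{marks of different levels occupy different positions}.

\begin{lemma}
\label{lem:key}
If finite intervals $I$ and $I'$ of deep walks $Y$ and $Y'$ carry the same nonempty string, then
\[
\sum_{j=2}^{K-1}\rho\bigl(M_j(I)-M_j(I')\bigr)\le C .
\]
\end{lemma}
\begin{proof}
Align the walks so that both intervals consist of the positions $0,\ldots,\ell-1$. Let $D\ge\ell$ be the first nonnegative position at which $Y$ and $Y'$ differ, with $D=\infty$ if there is none. Let $J\le K$ be the largest level such that, at some position in $[0,D)$, a tile of level $J$ ends in both walks. Level $0$ has this property, so $J$ exists.

By the backward rule, the tile of level $J$ containing position $0$ is shared. Starting with it, take the longest run of shared tiles of level $J$, and let $w$ be the walk formed by their labels. All these tiles end in $[0,D)$. We treat the levels below $J$ and the remaining levels separately.

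\medskip
\noindent
\textbf{Levels $2\le j<J$.} Shared tiles have the same subdivisions and the same marks. So if $w$ is infinite, these levels contribute nothing.

Suppose that $w$ is finite. Then $Y_J$ and $Y'_J$ continue after $w$ with the two different arcs $a$ and $b$ that leave some node $x$. By Lemma~\ref{lem:pairs}(c), provided $J\ge1$, the labels of level $J-1$ read
\begin{equation}
\label{eq:diverge}
\Phi(w)\,u_\Phi(x)\,aa^*\ldots\quad\text{in $Y$},\qquad\qquad
\Phi(w)\,u_\Phi(x)\,bb^*\ldots\quad\text{in $Y'$}.
\end{equation}
By Lemma~\ref{lem:pairs}(a) this pattern recurs at every level $i<J$. There is a run of shared tiles covering position $0$, followed by two tiles labelled $a,a^*$ in $Y$ and two tiles labelled $b,b^*$ in $Y'$. We call these four tiles \emph{special}. In each walk the two special tiles of level $i$ start at position
\[
p_i=D-|u_{\Phi^i}(x)|>0
\]
and end at position $D+1$. Here $D=p_0>p_1>\cdots>p_{J-1}$.

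Only the special tiles of level $j$ can contribute to $M_j(I)-M_j(I')$. There are three cases.
\begin{itemize}
\item $\ell\le p_j$. None of their marks lies in $[0,\ell)$, so the difference is zero.
\item $\ell>p_{j-2}$. The mark of the second special tile of level $j$ is the start of the tile of level $j-1$ that ends at $D+1$. That tile contains at least two tiles of level $j-2$, so it starts at or before $p_{j-2}$. This holds in both walks. Hence all four marks lie in $[0,\ell)$, and the difference is $a+a^*-b-b^*=\pm q_x\in Q$.
\item $p_j<\ell\le p_{j-2}$. The difference has $\ell_1$-norm at most $4$.
\end{itemize}
The last case occurs for at most two values of $j$. So the levels below $J$ contribute at most $8$ in total.

\medskip
\noindent
\textbf{Levels $j\ge J$.} These occur in the sum only if $J<K$. Then $Y_{J+1}$ and $Y'_{J+1}$ are images under $\Phi$. If we had $|w|\ge B$, Lemma~\ref{lem:recog} would give a position in $[0,D)$ at which a tile of level $J+1$ ends in both walks, contrary to the choice of $J$. Hence $|w|<B$.

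If $J=0$, then $\ell\le D=|w|<B$, so $I$ and $I'$ each contain fewer than $B$ marks of all levels together. If $J\ge1$, then the tiles of level $J-1$ displayed in (\ref{eq:diverge}) cover $[0,D+1]$. In each walk there are at most $A(B+2)$ of them. Every mark of level at least $J$ in $I$ is the start of one of these tiles, and different marks occupy different positions. So $I$ contains at most $A(B+2)$ such marks, and so does $I'$. In either case these levels contribute at most $2A(B+2)$ in total. \qed
\end{proof}

\begin{lemma}
\label{lem:lower}
$\kappa(S,T)\ge(K-2)\unc(G)/(\Delta C)$.
\end{lemma}
\begin{proof}
For each arc $e$ fix a deep walk $\Phi^{K+1}(y)$ such that $y$ begins with $e$. Since $\Phi(e)$ ends with $e$, this walk has a tile of level $K$ with label $e$. We identify the string $\Phi^K(e)$ with that tile, and the one-symbol string $e$ with its last position. Every block of a common partition of $S$ and $T$ thereby becomes an interval of a deep walk.

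Let $2\le j\le K-1$. On the string $\Phi^K(e)$ the value of $M_j$ is $\cnt{\Phi^{K-j}(e)}$. On the string $e$ it is zero, because that position is a mark of level $1$. Moreover, $M_j$ is additive when an interval is cut. Summing over the pairs $(I,I')$ of an optimal common partition and using (\ref{eq:fixed}), we get
\[
\sum_{(I,I')}\bigl(M_j(I)-M_j(I')\bigr)=\cnt{\Phi^{K-j}(g)}=g .
\]
Apply $\rho$ and sum over $j$. By subadditivity and Lemma~\ref{lem:key}, $(K-2)\rho(g)\le C\kappa(S,T)$. Lemma~\ref{lem:lattice} completes the proof. \qed
\end{proof}

\section{Inapproximability}
\label{sec:hard}

\subsection{From collections to binary strings}

We use an encoding due to Radcliffe, Scott and Wilmer~\cite{rsw}, in the form proved in~\cite[Section~6]{hurkens}. If $s,t$ are compatible strings of length $n$ over $\{0,\ldots,n-1\}$ and $\beta$ is the substitution $i\mapsto(10^{i+1}1)^{2n+1}$, then
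\begin{equation}
\label{eq:binary}
d(\beta(s),\beta(t))=d(s,t).
\end{equation}

\begin{theorem}
\label{thm:reduction}
For every $\Delta\ge3$ there is a constant $c>0$ with the following property. Given a simple graph $G$ with $m$ edges and degrees between $3$ and $\Delta$, and an integer $K\ge3$, one can construct in time polynomial in $mA^K$ compatible strings $s,t$ such that each of the five distances $d'$ satisfies
\[
cK\unc(G)-\frac mc\ \le\ d'(s,t)\ \le\ \frac{m+K\unc(G)}{c}.
\]
One may require either that the strings are binary, or that no symbol occurs more than $A^K+1$ times in each.
\end{theorem}
\begin{proof}
Let $s$ and $t$ be the concatenations, in any order, of the strings in $S$ and in $T$. A twist multiplies the largest symbol frequency in a collection by at most $\Delta+1$, which gives the bound $A^K+1$. Clearly $\kappa(s,t)\le\kappa(S,T)$.

Conversely, take a partition attaining $\kappa^{\pm}(s,t)$ and refine it at the at most $4m$ places where strings were concatenated. Every block is then a walk in $H$. As $H$ has no directed cycle of length two, the reverse of a walk with two or more arcs is not a walk. So all reversed blocks are single symbols, and $\kappa(S,T)\le\kappa^{\pm}(s,t)+4m$. The inequalities for $s,t$ now follow from Lemmas~\ref{lem:compare}, \ref{lem:upper} and~\ref{lem:lower}.

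For the binary version, rename the symbols and apply $\beta$. Since $\beta$ is a substitution, $\kappa(\beta(s),\beta(t))\le\kappa(s,t)$. By Lemma~\ref{lem:compare} and (\ref{eq:binary}), $3\kappa^{\pm}(\beta(s),\beta(t))\ge d(s,t)$. A further application of Lemma~\ref{lem:compare} gives the inequalities for $\beta(s),\beta(t)$, with a smaller $c$. \qed
\end{proof}

A single non-bipartite graph already shows that two copies of an instance can be much cheaper than one.

\begin{corollary}
\label{cor:double}
For infinitely many $n$ there are compatible binary strings $s,t$ of length $n$ with $d(s,t)=\Omega(\log n)$ and $d(ss,tt)\le144$.
\end{corollary}
\begin{proof}
Let $G$ be the complete graph on four vertices, so that $m=6$ and $\unc(G)=2$. The binary strings of Theorem~\ref{thm:reduction} have length $2^{O(K)}$ and flip distance $\Omega(K)$. By Lemmas~\ref{lem:compare} and~\ref{lem:upper}, $d(ss,tt)\le3\kappa(S+S,T+T)\le144$. \qed
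\end{proof}

\subsection{Hardness}

The Unique Games Conjecture~\cite{khot} states that for every $\eta>0$ there is an alphabet size for which it is NP-hard to distinguish unique games of value at least $1-\eta$ from those of value at most $\eta$. This statement is the main theorem of~\cite{ugt}. We need only the following consequence.

\begin{theorem}[\cite{kkmo,moo}]
\label{thm:kkmo}
The Unique Games Conjecture implies that, for all $0<\gamma<\frac12$ and $\eta>0$, it is NP-hard to distinguish edge-weighted graphs in which some bipartition leaves at most a fraction $\gamma+\eta$ of the weight uncut from those in which every bipartition leaves at least a fraction $\frac1\pi\arccos(1-2\gamma)-\eta$ uncut.
\end{theorem}

Our constants depend on $\Delta$, so we need a degree bound that is independent of the gap. The expander replacement of Papadimitriou and Yannakakis~\cite{py} provides one.

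\begin{lemma}
\label{lem:degree}
There are absolute constants $\Delta$ and $c_0>0$ such that, for every sufficiently small $\epsilon>0$, the Unique Games Conjecture implies NP-hardness of the following promise problem.

\smallskip
\noindent
\emph{Name: }{\sc Gap-UnCut}$(\epsilon)$\\
\emph{Input: }A simple graph $G$ with $m$ edges and all degrees between $3$ and $\Delta$.\\
\emph{Question: }Is $\unc(G)\le\epsilon m$, or is $\unc(G)\ge c_0\sqrt{\epsilon}\,m$?
\end{lemma}
\begin{proof}
Apply Theorem~\ref{thm:kkmo} with $\gamma=0.9\epsilon$ and small $\eta$, noting that $\arccos(1-2\gamma)\ge2\sqrt\gamma$. Scale and round the weights to polynomially bounded integers, and replace them by parallel edges. We find that it is NP-hard to distinguish $\unc(G_0)\le\epsilon m_0$ from $\unc(G_0)\ge\frac12\sqrt\epsilon\,m_0$ for multigraphs $G_0$ with $m_0$ edges. By tripling the edges and deleting isolated vertices we may assume that all degrees are at least $3$.

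For each vertex $v$ of $G_0$ take a simple expander on $\deg(v)$ vertices. Such graphs can be built in polynomial time, with degrees between $2$ and an absolute constant, and with edge expansion at least an absolute positive constant. For each expander vertex $i$, the graph $G$ has two adjacent vertices $i'$ and $i''$. For each expander edge $ij$ it has the edges $i'j''$ and $i''j'$. Finally, each edge end at $v$ is assigned its own vertex $i'$, and each edge of $G_0$ becomes an edge between the vertices assigned to its ends. Then $G$ is simple, its degrees lie between $3$ and an absolute constant, and $m_0\le m=O(m_0)$.

Putting every $i'$ on the side of its vertex $v$ and every $i''$ on the other side shows that $\unc(G)\le\unc(G_0)$. Conversely, take a bipartition of $G$ with $u$ uncut edges, and put each $v$ on the side of the majority of its vertices $i'$. If $ij$ is an expander edge with $i'$ and $j'$ on different sides, then the path $i',j'',j'$ contains an uncut edge. Since degrees are bounded, there are $O(u)$ such expander edges. By expansion, $O(u)$ vertices $i'$ are in a minority. Hence $\unc(G_0)=O(u)$. \qed
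\end{proof}

Our main result follows by combining this lemma with Theorem~\ref{thm:reduction}.

\begin{theorem}
\label{thm:main}
The Unique Games Conjecture implies the following for each of flip distance, reversal distance, transposition distance, edit distance with moves and MCSP.
\begin{enumerate}
\item[(a)] On binary strings, the problem is NP-hard to approximate within any constant factor.
\item[(b)] There is an absolute constant $c_1>0$ such that, for every sufficiently large fixed $k$, the problem is NP-hard to approximate within $c_1\sqrt{\log k}$ on strings in which each symbol occurs at most $k$ times.
\end{enumerate}
By \cite{ugt}, both statements therefore hold without hypothesis.
\end{theorem}
\begin{proof}
Let $K$ be a large constant, and apply Theorem~\ref{thm:reduction} to an instance of {\sc Gap-UnCut}$(1/K)$. This takes polynomial time. If $\unc(G)\le m/K$, then $d'(s,t)\le2m/c$. If $\unc(G)\ge c_0m/\sqrt K$, then
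\[
d'(s,t)\ge\bigl(cc_0\sqrt K-1/c\bigr)m .
\]
As $\Delta$ is absolute, so are $c$ and $A$, and the two bounds differ by a factor $\Omega(\sqrt K)$. For (a), use the binary strings and choose $K$ large enough. For (b), use the other pair of strings with $K=\lfloor\log_A(k-1)\rfloor$. \qed
\end{proof}

\section{Open problems}
\label{sec:open}

\textbf{The true ratio. } The best ratio for MCSP is now known to be superconstant and at most $O(\log n\log^*n)$. Our construction has polynomial size up to $K=\Theta(\log m)$, so it can carry gaps that grow with the input. However, Min UnCut has an $O(\sqrt{\log m})$-approximation~\cite{acmm}, which limits what can be obtained from it. Is there an $O(\sqrt{\log n})$-approximation for strings? By Corollary~\ref{cor:double}, its analysis could not rest on a lower bound that merely doubles when the instance is doubled.\\
\\
\textbf{Bounded repetition. } When every symbol occurs at most $k$ times, the gap between $\Omega(\sqrt{\log k})$ and the ratio $O(k)$ of~\cite{kw} is still wide. Can a ratio polylogarithmic in $k$ be achieved?\\
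\\
\textbf{Other lattices. } Every arc occurs in exactly two of the vectors $q_x$, and this is why the distance from $g$ to $Q$ is a cut problem. A construction with three occurrences per symbol might encode general systems of linear equations, and so give larger gaps without using unique games. We do not know whether such a construction exists.

\end{document}
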